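\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}^2}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\im}{Im}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On inflection points and ovals inside a deep nest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $k$ innermost ovals of a non-singular hyperbolic curve of
degree $2d$ carry at most the fraction $1-\frac1{2k}$ of the real inflection
points allowed by Klein's bound, up to an additive term $2k$. We construct
curves reaching the fraction $1-\frac1{2k-2}$ as $d\to\infty$.
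The same obstruction restricts the topology of all non-singular real curves of
degree $2d$: an oval of depth $d-k$ contains at most $(1-\frac1{4k})\,2d^2$
ovals. The order $1/k$ of this loss with respect to Harnack's bound is optimal.
Both restrictions come from the invariant $\Upsilon$ of knot Floer homology.
\end{abstract}

\maketitle

\section{Introduction}
Two bounds for a non-singular real algebraic curve of degree $\delta$ in $\RP$
date from 1876. By Harnack \cite{Har76}, it has at most
$\frac12(\delta-1)(\delta-2)+1$ connected components. By Klein \cite{Kle76}, it
has at most $\delta(\delta-2)$ real inflection points, and it is said to be
\emph{maximally inflected} when this number is reached. More precisely, a generic
curve satisfies
\begin{equation}\label{klein}
i+2t=\delta(\delta-2),
\end{equation}
where $i$ counts real inflection points and $t$ counts \emph{solitary
bitangents}, i.e. real lines tangent at two non-real points; see
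\cite{Ron98} and \cite{Vir88}. The possible distributions of inflection points
among the ovals are known for maximally inflected quartics \cite{BLdM12} and
hyperbolic sextics \cite{ABL14}. In this paper we show, in every even degree,
that the part of a curve lying inside a deep nest misses a definite proportion
of Harnack's bound and, for hyperbolic curves, of Klein's bound.

By a real inflection point we mean a real point at which the curve crosses its
tangent. The \emph{interior} $\Int(O)$ of an oval $O$ is the open disk that it
bounds. The \emph{depth} of $O$ is the number of ovals containing it, $O$
included. A curve is \emph{hyperbolic} with respect to a point $p$ not on it if
real lines through $p$ meet it in real points only. A non-singular hyperbolic
curve of degree $2d$ consists of $d$ nested ovals, which we number
$O_1,\dots,O_d$ starting from the innermost one.

Throughout the paper $2\le k<d$. We write $x_+=\max(x,0)$ and
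$$h(d,k)=d-k+\sum_{j\ge1}(d-jk)_++\sum_{j\ge1}(d-1-jk)_+ .$$
If $\rho$ is the remainder of $n$ modulo $k$, then
$2k\sum_{j\ge1}(n-jk)_+=n(n-k)+\rho(k-\rho)$. Hence
\begin{equation}\label{h}
h(d,k)\ \ge\ \frac{d(d-1)}k-k+\frac12+\frac1{2k}\ \ge\ \frac{d^2}k-d .
\end{equation}

\subsection{Inflection points on the inner ovals of a hyperbolic curve}
Denote by $I_k(C)$ the number of real inflection points on
$O_1\cup\dots\cup O_k$. Arroyo, Brugall\'e, and L\'opez de Medrano \cite{ABL14}
showed that $O_d$ can carry all the $4d(d-1)$ inflection points, and that
$I_2\le18$ for maximally inflected sextics. Their obstruction is specific to
degree 6. The following one holds in all even degrees.

\begin{thm}\label{T1}
Let $C$ be a non-singular hyperbolic curve of degree $2d$. Then
$$I_k(C)\ \le\ 4d(d-1)-2h(d,k)\ <\ \Big(1-\frac1{2k}\Big)\,4d(d-1)+2k .$$
\end{thm}

So a maximally inflected hyperbolic curve has at least $2d^2/k-2d$ inflection
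points outside its $k$ innermost ovals. The extreme case $h(d,d-1)=2$ shows that
its outer oval is never convex, which answers the question at the end of
\cite[Section 1]{ABL14}. For sextics we only get $I_2\le 20$. In large degree,
however, the coefficient $1-\frac1{2k}$ is sharp up to replacing $k$ by $k-1$.

\begin{thm}\label{T2}
\emph{(a)} There is a non-singular hyperbolic curve $C$ of degree $2d$ with
$$I_k(C)\ge\Big(1-\frac1{2k-2}\Big)\,4d^2-48kd .$$
\emph{(b)} If $k$ divides $d$, there is a non-singular maximally inflected
hyperbolic curve $C$ of degree $2d$ with $I_k(C)=(1-\frac1k)\,4d^2$.
\end{thm}

In other words, as $d\to\infty$ the smallest proportion of Klein's bound that
the $k$ innermost ovals must miss is $\frac1{2k}+O(k^{-2})$. Theorem \ref{T2} is
proved in Section \ref{sec:constr} by variations on Hilbert's method, and
Theorem \ref{T1} in Section \ref{sec:hyp}.

\subsection{Ovals inside a deep nest}
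We now drop the hyperbolicity assumption.

\begin{thm}\label{T3}
An oval of depth $d-k$ of a non-singular real curve of degree $2d$ in $\RP$
contains at most
$$\Big(1-\frac1{4k}\Big)\,2d^2$$
ovals. If $k$ divides $d$, there is such an oval containing at least
$(1-\frac1k)(1-\frac2k)\,2d^2$ ovals.
\end{thm}

In particular, a curve attaining Harnack's bound has more than
$\frac{d^2}{2k}-3d$ ovals that are not contained in a given oval of depth $d-k$.
For $k=2$, Petrovsky's inequality \cite{Pet38} gives the better coefficient
$\frac34$; this case is studied by Orevkov in \cite{Ore12}. For $k\ge3$ many of
the ovals in question may be even and many odd, and we know of no earlier
improvement of Harnack's bound by a term quadratic in $d$. Other restrictions on
curves with a deep nest can be found in \cite{Ore05}.

The upper bound of Theorem \ref{T3} is proved in Section \ref{sec:ovals}. Like
Theorem \ref{T1}, it follows from an inequality established in Section
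\ref{sec:ineq}, which rests on two ideas. The first is a variant of Orevkov's braid
method \cite{Ore99}, which builds on \cite{Rud83}. We replace his pencil of
lines by a convex polygon in the dual plane. The resulting braid is not
determined by the real picture, but its unknown part can be confined to $k$
strings. The second is the discovery of Feller and Krcatovich \cite{FK17} that the
invariant $\Upsilon$ of Ozsv\'ath, Stipsicz, and Szab\'o \cite{OSS17} is
sensitive to the number of strings. Floer homology was applied earlier to
singular complex plane curves, see for example \cite{BHL17}, and gauge theory to
real curves in \cite{Mik97}.

We do not determine the exact limiting coefficients for fixed $k$. It also
remains open whether the term $\frac1{2k}$ is asymptotically optimal among
maximally inflected curves, where Theorem \ref{T2}(b) leaves a factor 2.

\section{Constructions}\label{sec:constr}
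In this section curves lie in $\RR^2$ and are identified with their equations.
Hyperbolicity is meant with respect to the origin, and $S$ is the circle
$q:=1-x^2-y^2=0$. A node with two real branches is \emph{generic} if neither
branch has contact of order more than 2 with its tangent. We use two known facts.

\begin{prop}[{\cite[Proposition 3.1]{Ron98}, \cite{Nui68}}]\label{prop:known}
A generic node gives rise to two real inflection points on any small
non-singular real perturbation. Any hyperbolic curve has arbitrarily small
non-singular hyperbolic perturbations.
\end{prop}

It follows that if the only singular points of a union of maximally inflected
curves are generic nodes, then its small non-singular perturbations are
maximally inflected.

\subsection{Two curves meeting on their innermost ovals}
We run the construction of \cite[Section 2.1]{ABL14} on the innermost oval
instead of the outer one, and on two curves in turn.

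\begin{lemma}\label{lem:pair}
For any $\mu\ge1$ there are non-singular maximally inflected hyperbolic curves
$G$ and $G'$ of degree $2\mu$ whose innermost ovals meet transversely in
$4\mu^2$ points.
\end{lemma}

\begin{proof}
Choose open arcs $\Omega_0\supset\Omega_1\supset\cdots$ of $S$, each containing
the closure of the next. Let $P_t$ be a set of $4\lceil t/2\rceil$ points of
$\Omega_{t-1}\setminus\overline{\Omega}_t$, with an odd number in each of the two
components. Let $L_t$ be a product of $2\lceil t/2\rceil$ real lines cutting out
$P_t$ on $S$. We put
$$H_{-1}=H_0=1,\qquad H_{t+2}=qH_t+\epsilon_{t+2}L_{t+2},\qquad
1\gg|\epsilon_1|\gg|\epsilon_2|\gg\cdots .$$
We claim that for suitable signs, each $H_t$ with $t\ge1$ is non-singular,
hyperbolic, maximally inflected, and has the following properties.
\begin{enumerate}
\item The points of $H_t\cap S=P_t$ are generic nodes of $H_t\cup S$. They lie on
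the innermost oval of $H_t$, and $\Omega_t$ lies inside this oval.
\item If $t\ge2$, all intersections of $H_t$ and $H_{t-1}$ are real and
transverse. They lie inside $S$ and on both innermost ovals.
\end{enumerate}
For the ellipses $H_1$ and $H_2$, the sign is determined by (1). Then $H_2$ runs
inside $S$ along $S\setminus\Omega_1\supset P_1$, which gives (2).

Let $W$ be the convex region lying inside both $S$ and the innermost oval of
$H_t$. The even set $P_{t+2}$ lies in one arc of $S\setminus P_t$, so $L_{t+2}$ has
constant sign on $P_t$. Choose the sign of $\epsilon_{t+2}$ so that $W$ recedes from
all these nodes. Then $H_{t+2}$ has one more nested oval than $H_t$, so it is
hyperbolic, and it is maximally inflected by Proposition \ref{prop:known}. Its
innermost oval is close to $\partial W$, and $C^2$-close to $S$ along $\Omega_t$.
This oval runs inside $S$ along $\Omega_t\setminus\Omega_{t+1}$ and, by the parity
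condition, outside $S$ along $\Omega_{t+2}$. This gives (1). The points of
$H_{t+2}\cap H_{t+1}$ are close to those of $(H_t\cap H_{t+1})\cup P_{t+1}$, which
gives (2). We take $G=H_{2\mu}$ and $G'=H_{2\mu-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(b) and of the existence part of Theorem \ref{T3}]
Let $d=k\mu$. By \cite{Har76} there is a non-singular real curve
$\Phi(X,Y,Z)=0$ of degree $k$ with $\frac12(k-1)(k-2)$ ovals disjoint from $Z=0$,
and such that $\Phi(X,Y,0)=\prod_{i=1}^k(X+c_iY)$ with distinct real $c_i$. For
small $\epsilon$, the $k$ curves $G+c_i\epsilon G'$ are hyperbolic and maximally
inflected. Any two of them meet exactly at $G\cap G'$. Their non-innermost ovals
form a nest of $d-k$ ovals surrounding the innermost ones.

Perturb the $k$ curves generically, and then perturb their union to a non-singular
hyperbolic curve. It is maximally inflected. Innermost ovals of hyperbolic curves
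have no inflection points, so $I_k=2\binom k2 4\mu^2=(1-\frac1k)4d^2$.

Consider next $\Phi(G,\epsilon G',\epsilon')=0$ with $0<\epsilon'\ll\epsilon$. The nest
of $d-k$ ovals persists, and all other real points lie inside it. Since
$(G,\epsilon G')$ are local coordinates at each of the $4\mu^2$ points of $G\cap G'$,
there are $\frac12(k-1)(k-2)$ ovals near each of them. A generic small
perturbation is the required curve.
\end{proof}

\subsection{Proof of Theorem \ref{T2}(a)}
The factor 2 is gained by using tangencies with $S$ in place of transverse
intersections. Put $s=x^2$. Let $0<a<b<1$, and let $I\subset(a,b)$ be a closed
interval. A real polynomial $g(s,q)=q^\mu+\cdots$ of total degree $\mu\ge2$ is
\emph{of type $(a,I,b)$} if:
\begin{itemize}
\item for $s\in[0,2]$ it has $\mu$ distinct real roots $q$, all in
$(-\frac12,\frac12)$;
\item $g(s,0)=c(s-a)(s-b)P(s)^2$, where $c>0$ and $P$ has degree
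$\lfloor\mu/2\rfloor-1$ and simple roots, all interior to $I$;
\item the number of roots $q\ge0$ is two for $0\le s<a$, one for $a<s<b$, and zero
for $b<s\le 2$.
\end{itemize}
Then $g(x^2,1-x^2-y^2)=0$ is a hyperbolic curve of degree $2\mu$, whose $j$-th oval
corresponds to the $j$-th largest root.

\begin{lemma}\label{lem:step}
Let $g$ be of type $(a,I,b)$, let $I<a'<b<I'<b'<1$, and let $A>0$. There are
polynomials $g_\epsilon$ tending to $qg$ as $\epsilon\to0$ such that, for small
$\epsilon>0$, the polynomial $g_\epsilon$ has degree $\mu+1$ and type $(a',I',b')$.
Moreover, at each root of $P$, the smaller of its two positive roots has first
derivative tending to $0$ and second derivative less than $-A$.
\end{lemma}

\begin{proof}
Let $L=(s-a')(s-b')P_1(s)^2$, where $P_1$ has the degree and roots required by the new
type. Put
$$g_\epsilon=q\big(g+\epsilon M(s)\big)+\epsilon^2L(s),$$
where $\deg M<\deg P$; the values of $M$ at the roots of $P$ are chosen below.
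Away from the zeros of $g(s,0)$, the roots of $g$ persist and the new root is
asymptotic to $-\epsilon^2L(s)/g(s,0)$. Near a zero of $g(s,0)$, write
$g+\epsilon M=\omega\cdot(q-q_\epsilon(s))$ with $\omega$ non-vanishing. The two small
roots solve
$$q(q-q_\epsilon)=-\epsilon^2L/\omega .$$
At $a$ we have $\omega<0<L$, and at $b$ we have $L<0<\omega$. In both cases one small
root is positive and the other is negative.

At a root $s_0$ of $P$ we have $g=\alpha q-\beta(s-s_0)^2+\cdots$ with $\alpha,\beta>0$,
and $L(s_0)>0$. Choose $M(s_0)=-m$ with $m>2\sqrt{\alpha L(s_0)}$. Since $q_0\ge0$, we
have $q_\epsilon>0$ and $q_\epsilon^2/4>\epsilon^2L/\omega$ near $s_0$. So the two small
roots are positive and distinct. These signs show that $g_\epsilon$ has the
required type.

In the coordinates $q=\epsilon\eta$, $s=s_0+\sqrt\epsilon\,\sigma$, the curve tends to
$\alpha\eta^2-(\beta\sigma^2+m)\eta+L(s_0)=0$. This rescaling preserves second
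derivatives, and the smaller root satisfies
$$\eta''(0)=\frac\beta\alpha\Big(1-\frac m{\sqrt{m^2-4\alpha L(s_0)}}\Big).$$
This is less than $-A$ if $m$ is close enough to $2\sqrt{\alpha L(s_0)}$.
\end{proof}

Put $r=k-1$ and $T=d-2r$. We may assume $T\ge0$, since otherwise the claimed bound
is negative. Choose points and intervals
$$0<a_0<I_1<a_1<b_1<I_2<a_2<b_2<\dots<I_{T+r}<a_{T+r}<b_{T+r}<1 .$$
For $1\le t\le r$, let $g_t=(q-c_t(a_0-s))(q-c_t(b_t-s))$ with distinct small $c_t>0$.
It has type $(a_0,I_t,b_t)$. For $t=1,\dots,T$ in turn, apply Lemma \ref{lem:step} to
$g_t$ to get $g_{t+r}$ of type $(a_t,I_{t+r},b_{t+r})$. Each time we take $A$ large, and
$\epsilon$ small with respect to all earlier choices. The polynomial $P$ of $g_t$ has
$n_t=\lfloor\frac{t-1}{2r}\rfloor$ roots.

After step $t$, the product $g_{t+1}\cdots g_{t+r}$ has exactly $k$ positive roots over
$I_t$: two from $g_{t+r}$ and one from each other factor. Consider the interval between
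two consecutive roots of $P$, and its midpoint.

The smaller positive root of $g_{t+r}$ is $C^2$-small at the midpoint, so the
corresponding oval is curved like $S$ there. At the ends of the interval it is
curved the opposite way, since $A$ is large. This gives two inflection points in
each quadrant.

The larger positive root of $g_{t+r}$ is smaller than the positive roots of the other
$r-1$ factors at the ends of the interval. At the midpoint it is greater, because
those roots were created after $g_t$, with much smaller parameters. This gives at
least $2(r-1)$ crossings in each quadrant.

Later steps perturb these roots slightly and add much smaller ones. So the
inflection points and crossings survive, and they lie on the $k$ largest roots of the
final product $g_{T+1}\cdots g_{T+r}$. This product defines a hyperbolic curve of degree
$2d$. Perturb its factors so that the crossings become generic nodes, and apply
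Proposition \ref{prop:known}. Since $n_t\ge\frac t{2r}-1$, we obtain
$$I_k\ge4(4r-2)\sum_{t=1}^T(n_t-1)\ge8(2r-1)\Big(\frac{d^2}{4r}-3d\Big)
\ge\Big(1-\frac1{2r}\Big)4d^2-48kd .$$
This proves Theorem \ref{T2}(a).\qed

\section{Obstructions}
A small perturbation preserves the ovals of a non-singular curve, and does not
decrease the number of inflection points on any of them. So we let $C=\{F=0\}$ be a
generic real curve of degree $2d$, with real part $\RR C$. We assume that $C$ has
nested ovals $O_{k+1},\dots,O_d$, numbered from the inside, and that $p=(0:0:1)$ is a
generic point of $\Int(O_{k+1})$.

\subsection{An inequality for polygons in the dual plane}\label{sec:ineq}
We work in the double cover $S^2$ of $\RP$. Outside the two lifts of $p$ we use
coordinates $(\phi,z)\in\RR/2\pi\ZZ\times\RR$, corresponding to the point
$(\cos\phi:\sin\phi:z)$. The disk $\Int(O_j)$ lifts to two antipodal disks with disjoint
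closures. Let $R_j$ be the one containing the pole $z=+\infty$. The real lines not
passing through $p$ are the graphs
$$z=\ell_\xi(\phi):=\xi_1\cos\phi+\xi_2\sin\phi,\qquad\xi\in\RR^2 .$$

Consider a compact convex polygon
$$K=\{\xi:\ \ell_\xi(\phi_i)\le z_i\ \text{ for } i=1,\dots,n\},\qquad
\phi_1<\dots<\phi_n<\phi_{n+1}=\phi_1+2\pi,$$
where each inequality defines a side. In particular $\phi_{i+1}-\phi_i<\pi$. We call $K$
\emph{admissible} if the points $v_i=(\phi_i,z_i)$ lie in $R_{k+1}$, and $\partial K$ meets
the dual curve of $C$ transversely, away from its singular points and from the vertices
of $K$. Let $i_K$ and $t_K$ be the numbers of real inflectional tangents and of solitary
bitangents in $K$.

If $\xi$ is on the $i$-th side, the graph of $\ell_\xi$ passes through $v_i$. For $k<j\le d$,
let $(a_j,b_j)$ be the maximal interval around $\phi_i$ over which this graph lies in
$R_j$. Since $\overline R_j$ is disjoint from its antipode,
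\begin{equation}\label{order}
a_d<\dots<a_{k+1}<\phi_i<b_{k+1}<\dots<b_d<a_d+\pi .
\end{equation}
Let $\xi$ run once counterclockwise around $\partial K$. The functions $a_j$ and $b_j$
increase by $2\pi$ in total, and are continuous except for finitely many \emph{jumps}. Along a
side, jumps occur only when the line is tangent to $O_j$. At a vertex, $v_i$ is replaced
by $v_{i+1}$, and the new values $a'_j,b'_j$ satisfy
\begin{equation}\label{vertex}
a_j\le a_j',\qquad b_j\le b_j',\qquad b_d'<a_d+\pi .
\end{equation}
The last inequality holds because the graph lies in $\overline R_d$ over
$[\phi_{i+1},b_d']$, and in its antipode over $[a_d+\pi,\phi_i+\pi]$. A jump is
\emph{forward} if it increases the function. Let $J$ be the total number of forward jumps
of all the $a_j$ and $b_j$.

The next proposition follows from Lemmas \ref{lem:ups} and \ref{lem:bands} below.

\begin{prop}\label{prop:main}
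If $K$ is admissible, then $i_K+2t_K+J\ge2h(d,k)$.
\end{prop}

Let $B_d$ be the braid group, with generators $\sigma_1,\dots,\sigma_{d-1}$ and full twist
$\Delta^2$. A positive (resp. negative) \emph{band} is a conjugate of $\sigma_1$ (resp.
$\sigma_1^{-1}$). The exponent sum is denoted by $e$.

\begin{lemma}\label{lem:ups}
Let $\beta\in B_k\subset B_d$. Any expression of $\Delta^4\beta^{-1}$ as a product of bands
contains at least $h(d,k)$ positive bands.
\end{lemma}

\begin{proof}
For a knot $L$ put $\upsilon(L)=-k\,\Upsilon_L(2/k)$. We use the following facts.
\begin{itemize}
\item If $L$ and $L'$ are joined by a smooth cobordism of genus $g$, then
$|\upsilon(L)-\upsilon(L')|\le2g$; see \cite{OSS17}.
\item If $L$ is the closure of $\alpha\in B_k$, then $\upsilon(L)\ge e(\alpha)-k+1$; see
\cite[Section 3]{FK17}.
\item The torus knot $T_{n,n+1}$ has $\Upsilon(t)=-i(i+1)-\frac12n(n-1-2i)t$ on
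$[\frac{2i}n,\frac{2i+2}n]$, and
$\Upsilon_{T_{d,2d-1}}=\Upsilon_{T_{d,d+1}}+\Upsilon_{T_{d-1,d}}$; see
\cite[Propositions 2.1 and 2.2]{FK17}.
\end{itemize}
The third fact gives $\upsilon(T_{n,n+1})=n(n-1)-2\sum_{j\ge1}(n-jk)_+$, and therefore
$$\upsilon(T_{d,2d-1})=2d(d-1)-2(k-1)-2h(d,k).$$

Multiplying $\beta$ on the left by a positive word of $B_k$ only adds negative bands. So we
may assume that $\beta$ is a pure braid. Suppose that there are $n_+$ positive and $n_-$
negative bands, so that $e(\beta)=2d(d-1)-n_++n_-$. Put $\theta=\sigma_1\cdots\sigma_{d-1}$.
The closure $L$ of $\beta\theta^{-1}$ is a knot. By Markov moves it is the closure of
$\beta\sigma_{k-1}^{-1}\cdots\sigma_1^{-1}\in B_k$, so $\upsilon(L)\ge e(\beta)-2(k-1)$. The
closure of $\Delta^4\theta^{-1}=\theta^{2d-1}$ is $T_{d,2d-1}$, and the bands give a cobordism
of genus $\frac12(n_++n_-)$ between it and $L$. Hence
$$\upsilon(T_{d,2d-1})\ge e(\beta)-2(k-1)-n_+-n_-=2d(d-1)-2(k-1)-2n_+ .\qedhere$$
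\end{proof}

Put $f_\xi(\phi)=F(\cos\phi,\sin\phi,\ell_\xi(\phi))$. In the coordinate $e^{2i\phi}$ on the
Riemann sphere it has $2d$ roots, and the half $\im\phi\ge0$ becomes the unit disk $D$. For
$\xi\in\partial K$, let $Z^+(\xi)$ (resp. $Z^-(\xi)$) consist of the roots in the interior of $D$
together with the real roots at which $f_\xi'\le0$ (resp. $f_\xi'\ge0$). Each of these sets has
$d$ distinct points and depends continuously on $\xi$: a double real root belongs once to each.
They define two braids $\beta^\pm\in B_d$.

\begin{lemma}\label{lem:bands}
The braids $\beta^\pm$ are products of $n^\pm$ bands, with $n^++n^-=i_K+2t_K$.
\end{lemma}

\begin{proof}
Suppose first that a real line $Y=\alpha_1X+\alpha_0$ is simply tangent to a non-singular complex
curve at a non-real point $(X_0,Y_0)$. The discriminant of the two nearby intersection points is
a complex function of $(\alpha_1,\alpha_0)\in\RR^2$. Its differential is a non-zero multiple of
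$X_0\,d\alpha_1+d\alpha_0$, hence invertible. So such a tangency survives perturbations of the
curve, and the two points undergo a half twist when the line moves around it.

Let $C'$ be a generic complex curve very close to $F+i\epsilon(x^2+y^2)^d=0$, where $\epsilon>0$ is
small. It has no real points. Each of its points therefore lies in a unique half of a
complexified real line, and these halves form a 2-sphere. The resulting map $C'\to S^2$ is a
covering of degree $d$, simply branched at the points where the tangent of $C'$ is real. By the
Riemann--Hurwitz formula there are $2d-\chi(C')=4d(d-1)$ such points.

Each solitary bitangent of $C$ gives two of them. Each real inflection point gives at least one.
Indeed, in suitable real affine coordinates $C$ is the graph $Y=X^3+\cdots$, and the perturbation
adds $i\epsilon c+\cdots$ with $c\in\RR\setminus\{0\}$. Put $X=\epsilon^{1/3}\zeta$. As
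$\epsilon\to0$, the condition that the tangent be real becomes $\im(3\zeta^2)=\im(ic-2\zeta^3)=0$.
This system has the non-degenerate solution $\zeta=-i\sqrt[3]{c/2}$. By \eqref{klein} we have found
all the branch points. So exactly $i_K+2t_K$ of them lie over $K$, and none lies over $\partial K$.

A simple real root of $f_\xi$ moves by about $-i\epsilon/f'_\xi$. Hence for $\xi\in\partial K$ the
points of $C'$ in the half $D$ of the line are close to $Z^+(\xi)$, and the conjugates of those in
the other half are close to $Z^-(\xi)$. Thus $\beta^\pm$ are products of the local monodromies
around the branch points over $K$ in the respective halves.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The sign of $F$ just inside $O_j$ is constant. So one of the two roots $a_j,b_j$ belongs to $Z^+$
all along $\partial K$, and the other to $Z^-$. Call these points \emph{marked}. Let $J^\pm$ be the
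number of forward jumps of marked points in $Z^\pm$, so that $J=J^++J^-$.

At a jump, a mark passes from one point of the configuration to another, along an arc of
$\partial D$. At a vertex of $K$ we perform the jumps in the order
$b_d,\dots,b_{k+1},a_{k+1},\dots,a_d$. By \eqref{order} and \eqref{vertex}, the arc of a jump then
never contains another marked point.

Modify $\beta^\pm$ by inserting at each jump a half twist along this arc, pushed slightly outside
$D$, in which the marked point takes the outer track. This half twist is positive exactly when the
jump is forward. The new braid is a product of bands, of which at most $n^\pm+J^\pm$ are positive.

In the new braid the marks follow $d-k$ strings. These keep their cyclic order, and each of them
turns twice around $D$, since $\phi$ increases by $2\pi$. No string lies radially outside a marked
one. So we can push the marked strings to a large circle and deform their motion to a rigid
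rotation by two turns. The other $k$ strings stay in a smaller concentric disk. The new braid is
therefore conjugate to $\Delta^4\beta^{-1}$ with $\beta\in B_k$. Lemma \ref{lem:ups} gives
$n^\pm+J^\pm\ge h(d,k)$. We add these two inequalities and apply Lemma \ref{lem:bands}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{sec:hyp}
Let $C$ be hyperbolic with respect to $p$. Then $R_j=\{z>\lambda_j(\phi)\}$ for $1\le j\le d$, where
$\lambda_1>\dots>\lambda_d$ are analytic functions. The inflection points of $O_j$ are the sign
changes of $\lambda_j+\lambda_j''$.

\begin{lemma}\label{lem:K}
There is an admissible polygon containing no inflectional tangent of $O_1,\dots,O_k$.
\end{lemma}

\begin{proof}
The tangent to $O_j$ at $\phi$, with $j\le k$, passes above every point $(\phi,z)$ with
$z<\lambda_k(\phi)$. So finitely many generic points $v_i$ between the graphs of $\lambda_{k+1}$ and
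$\lambda_k$ define a bounded set $K$ avoiding all these inflectional tangents. If $K$ is non-empty,
we are done after discarding redundant inequalities. Otherwise raise all the $z_i$ by the same
amount, which keeps the $v_i$ in $R_{k+1}$. By genericity, $K$ first appears as a single point off
the dual curve. Slightly later it is a triangle disjoint from that curve.
\end{proof}

\begin{lemma}\label{lem:rolle}
The ovals $O_{k+1},\dots,O_d$ carry at least $J$ inflection points whose tangents are not in $K$.
\end{lemma}

\begin{proof}
As $\xi$ moves along the $i$-th side, $\ell_\xi$ decreases on $(\phi_i-\pi,\phi_i)$ and increases on
$(\phi_i,\phi_i+\pi)$. With \eqref{vertex}, this shows that $a_j$ and $b_j$ are non-decreasing. So the
open intervals jumped over by $a_j$ are disjoint modulo $2\pi$, and likewise for $b_j$.

Consider a jump from $\alpha$ to $\alpha'$ at $\xi\in\partial K$. Let $v=(\phi_0,z_0)$ be the point
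$v_i$ of the current side. At a vertex, take $v=v_{i+1}$ for a jump of $a_j$, and $v=v_i$ for a jump
of $b_j$. By \eqref{order} and \eqref{vertex}, the function $s(\phi)=\sin(\phi_0-\phi)$ is positive
on $[\alpha,\alpha']$ for a jump of $a_j$, and negative for a jump of $b_j$. Put $g=\lambda_j-\ell_\xi$.
The tangent to $O_j$ at $\phi$ passes through $(\phi_0,z_0+\tau(\phi))$, where
$$\tau=g\cos(\phi_0-\phi)+g's=s^2\,(g/s)',\qquad\tau'=(\lambda_j+\lambda_j'')\,s .$$
At $\alpha$ and $\alpha'$ we have $g=0$ and $g's\le0$, so $\tau\le0$. Since $g/s$ vanishes at both ends
but not identically, $\tau$ has a positive maximum in $(\alpha,\alpha')$. This is an inflection point.
Its tangent passes above $v$, so it is not in $K$. There $\lambda_j+\lambda_j''$ goes from positive to
negative for a jump of $a_j$, and from negative to positive for a jump of $b_j$. Hence different
jumps give different points.
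\end{proof}

Take $K$ as in Lemma \ref{lem:K}. By \eqref{klein} and Lemma \ref{lem:rolle},
$$I_k(C)+J+i_K+2t_K\le4d(d-1).$$
Theorem \ref{T1} now follows from Proposition \ref{prop:main} and \eqref{h}.\qed

\subsection{Proof of the upper bound in Theorem \ref{T3}}\label{sec:ovals}
Let $O_{k+1}$ be the given oval of depth $d-k$, and let $O_{k+2},\dots,O_d$ be the ovals containing it.
Call \emph{inner} the $N$ ovals contained in $O_{k+1}$, and choose $p$ outside all of them. If
$3k\ge2d$, Harnack's bound gives $N\le2d^2-3d+1\le 2d^2-\frac{d^2}{2k}$. So we assume $3k<2d$.

Choose a closed disk $E\subset\Int(O_{k+1})$ containing $p$ and the inner ovals in its interior. We
claim that $E$ lies in an affine chart. Otherwise the convex hull of its lift in $S^2\subset\RR^3$
contains the origin. Since this lift is connected, the origin is a convex combination of three of its
points, by Fenchel's refinement of Carath\'eodory's theorem. These points alternate with their antipodes
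on a great circle. The corresponding line meets $O_{k+1}\cup\dots\cup O_d$ in at least $6(d-k)>2d$
points, which is impossible.

We may thus take for $E$ a generic polygon in an affine chart. Let $B$ be its convex hull, and let $K$
be the set of lines missing $\Int B$. This is an admissible polygon, whose points $v_i$ are the lifts
of the vertices of $B$. Since $E$ is connected and contains these vertices, an arc of $\RR C$ that
enters $B$ through a side leaves it through the same side.

A \emph{fold} is a point of $\RR C$ whose tangent belongs to $\partial K$. Let $2u$ be the number of
folds, and $2w$ the number of points of $\RR C\cap\partial B$. Let $\nu$ be the number of points of the
non-inner ovals whose tangent passes through $p$. Each inner oval has at least two tangents through
$p$, and $C$ has class $2d(2d-1)$. Therefore
\begin{equation}\label{class}
2N+\nu\le2d(2d-1).
\end{equation}

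\begin{lemma}\label{lem:J}
One has $J\le u+w$.
\end{lemma}

\begin{proof}
Fix $j$. As $\xi$ runs around $\partial K$, intersection points of $\partial R_j$ with the graph of
$\ell_\xi$ are born and die in pairs, at the folds of $O_j$. Let $u'$ and $u''$ be the numbers of births
in the left window $(\phi_i-\pi,\phi_i)$ and in the right window $(\phi_i,\phi_i+\pi)$. Then $O_j$ has
$2(u'+u'')$ folds. Let $2w'$ be the number of points of $\partial R_j$ on the lift of $\partial B$ through
the $v_i$, and $2w''$ the number on the antipodal lift. At the vertices of $K$ the right window loses
$2w'$ points and gains $2w''$ points in total. So the number of deaths in it is $u''+w''-w'$.

Along a side, $a_j$ jumps forward only at a birth in the left window, and $b_j$ only at a death in the
right window. At a vertex they jump only if $\partial R_j$ meets the segment $v_iv_{i+1}$. It then meets it
at least twice, so this happens at most $w'$ times. Hence the number of forward jumps of $a_j$ and $b_j$ is at most
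$$u'+(u''+w''-w')+2w'=(u'+u'')+(w'+w'').$$
It remains to sum over $j$.
\end{proof}

Let $\Sigma$ be the quotient of $C$ by complex conjugation. It is a compact connected surface with boundary
$\RR C$, and $\chi(\Sigma)=3d-2d^2$. Let $\gamma$ be the map from $\Sigma$ to the real dual plane that sends
a pair of conjugate points to the line joining them, and a real point to its tangent. In the interior of
$\Sigma$ it is a local diffeomorphism, except at the tangency points of solitary bitangents. The set
$\gamma^{-1}(\partial K)$ consists of circles and of $u$ arcs ending at the folds. It cuts $\Sigma$ into
$\Sigma_K=\gamma^{-1}(K)$ and a complementary compact surface $\Sigma'$.

\begin{lemma}\label{lem:low}
One has $\chi(\Sigma')\ge h(d,k)-2d(d-1)$.
\end{lemma}

\begin{proof}
We integrate with respect to the Euler characteristic, as in Viro's proof of \eqref{klein} in
\cite{Vir88}. For $\xi\in K$, let $\rho(\xi)$ be the number of distinct real intersection points of the line
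with $C$, and $m(\xi)$ the number of those at which it is tangent. Counting roots of $f_\xi$ gives
$$2\,\#\gamma^{-1}(\xi)=2d-\rho(\xi)+m(\xi),$$
except that one must subtract 1 for an inflectional tangent and 2 for a solitary bitangent.

The points of $\RR C$ with tangent in $K$ form $u$ closed arcs and some circles, so $\int_Km\,d\chi=u$. The
lines of $K$ through a given point of $\RP\setminus\Int B$ form a closed segment or a point, so
$\int_K\rho\,d\chi=\chi(\RR C\setminus\Int B)=w$. Hence $2\chi(\Sigma_K)=2d-w+u-i_K-2t_K$, and
$$\chi(\Sigma')=\chi(\Sigma)-\chi(\Sigma_K)+u=\tfrac12(i_K+2t_K+u+w)-2d(d-1).$$
We conclude by Lemma \ref{lem:J} and Proposition \ref{prop:main}.
\end{proof}

\begin{lemma}\label{lem:up}
One has $\chi(\Sigma')\le2d+\frac\nu2-N$.
\end{lemma}

\begin{proof}
The inner ovals lie in $\Int B$, so they are boundary circles of $\Sigma'$. Call a boundary circle
\emph{mixed} if it meets $\gamma^{-1}(\partial K)$, and let $c$ be the number of mixed circles. If $c=0$, then
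$\Sigma'$ is empty (and $N=0$) or equal to $\Sigma$, so $\chi(\Sigma')\le2-N$. Otherwise each component of
$\Sigma'$ has a mixed circle, so $\chi(\Sigma')\le c-N$. It remains to prove that $c\le2d+\frac\nu2$.

A boundary circle pushed into the interior of $\Sigma'$ is two-sided. Its image under $\gamma$ is therefore an
orientation-preserving loop, and crosses the line dual to $p$ an even number of times. So at most $\nu/2$ mixed
circles contain a point of $\RR C$ whose tangent passes through $p$.

Let $\Gamma$ be one of the other mixed circles. We define a continuous map $\pi:\Gamma\to\partial K$. Over
$\partial K$ we put $\pi=\gamma$. The rest of $\Gamma$ consists of real points $x$ whose tangent $T_x$ meets
$\Int B$ and misses $p$. If $x\notin B$, the lines through $x$ meeting $B$ form an interval whose ends belong to
$\partial K$. Let $\pi(x)$ be the end such that $T_x$ lies between it and the line $xp$. On an arc of $\RR C\cap B$,
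let $\pi$ be the line of the side through which this arc enters and leaves $B$.

The map $\pi$ is monotone. Indeed, along a real arc of $\Gamma$ the line $xp$ rotates about $p$ in a constant
direction. If $x\notin B$ and $\pi(x)$ touches $B$ at the vertex $v$, then $T_x$ crosses the segment $pv$. So
$\pi(x)$ rotates about $v$ in the opposite direction. Over $\partial K$ the map $\pi$ is a local homeomorphism. At a
fold, the nearby lines of $\partial K$ have two real intersection points near the fold on one side, and two
non-real ones on the other. So $\pi$ does not turn back there.

Since $\pi$ is not constant, it is surjective. Thus a generic line of $\partial K$ contains a point of $C$
lying over each such circle $\Gamma$, and there are at most $2d$ of these circles.
\end{proof}

Lemmas \ref{lem:low} and \ref{lem:up} give
\begin{equation}\label{last}
N\le2d^2-h(d,k)+\frac\nu2 .
\end{equation}
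With \eqref{class} and \eqref{h} we obtain $2N\le4d^2-d-h(d,k)\le4d^2-d^2/k$. This completes the proof of
Theorem \ref{T3}.\qed

\begin{rem}
Suppose that the only non-inner ovals are $O_{k+1},\dots,O_d$, and that they are transverse to the lines through
$p$. Then $\nu=0$, and \eqref{last} gives $N\le(1-\frac1{2k})\,2d^2+d$. This is the coefficient of Theorem
\ref{T1}. It is Petrovsky's coefficient for $k=2$, and tends to Harnack's as $k\to\infty$. We do not know whether
it holds without this assumption.
\end{rem}

\end{document}
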